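\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{assu}[theo]{Assumption}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\def\bbR{\mathbb{R}}
\def\tr{\operatorname{tr}}
\def\eps{\varepsilon}
\def\DD{\mathcal{D}}
\def\EE{\mathcal{E}}
\def\UU{\mathcal{U}}
\def\WW{\mathcal{W}}
\def\sfX{\mathsf{X}}
\def\sfZ{\mathsf{Z}}
\def\bfB{\mathbf{B}}
\def\bfL{\mathbf{L}}
\def\bfM{\mathbf{M}}
\def\bfN{\mathbf{N}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{Asymptotically flat solutions of the semiclassical Einstein equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
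\maketitle

\begin{abstract}
We construct static, asymptotically flat and geodesically complete solutions of the four-dimensional semiclassical Einstein equation with positive mass. The matter is a massive, conformally coupled scalar field in a Hadamard state, and its vacuum polarization is included exactly. The states are induced from the ground state by shifting the field with classical solutions. We assume that the particle mass $m$ is small in Planck units and that one renormalization constant has the sign which excludes a tachyon. Then a solution exists for every particle number $N$ up to a fixed multiple of $m_{\mathrm{Planck}}^2/m^2$. For integer $N$ the state can be chosen pure. As a by-product, we derive the ground state of the Schr\"odinger--Newton equation from semiclassical gravity, even for a single particle.
\end{abstract}

\section{Introduction}

The algebraic approach to quantum field theory on curved spacetimes assigns to each Hadamard state $\omega$ of a free field a smooth and conserved stress-energy tensor $T_{ab}(\omega)$ \cite{Wald,Moretti,HW}. This gives a precise meaning to the semiclassical Einstein equation
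\begin{equation}\label{eqn:SCE}
G_{ab}=8\pi G\,T_{ab}(\omega)~,
\end{equation}
whose unknowns are the metric and the state. Rigorous solutions are known for cosmological spacetimes \cite{PS,GS,MPS} and for the Einstein static universe \cite{Sanders}. The static and the spherically symmetric equations have been formulated as constrained initial value problems \cite{JAstatic,JV}. Special two-point functions with $T_{ab}$ proportional to $g_{ab}$ are studied in \cite{JAstealth}, and black hole metrics based on a reformulated subtraction scheme in \cite{dRM}. The linearization around Minkowski spacetime is analysed in \cite{GMMPS}. A recent survey is \cite{JAreview}.

These results leave out the most familiar situation in gravitational physics, an isolated body. To the best of our knowledge, it has not been shown that a lump of quantum matter in a Hadamard state can produce an asymptotically flat solution of (\ref{eqn:SCE}). The natural candidates are boson stars \cite{Kaup,RB}. Their semiclassical treatments \cite{RB,Alcubierre} use normal ordering, that is, they discard the stress-energy tensor of the ground state. What remains is a classical system, for which existence is known \cite{BW}. The discarded term is small, but it is nonlocal and contains the highest derivatives of the metric, so it is a singular perturbation. It is also left out when the Schr\"odinger--Newton equation \cite{Diosi} is extracted from (\ref{eqn:SCE}), a step whose status has been debated \cite{Bahrami,AH}.

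The aim of this paper is to construct such solutions for a massive, conformally coupled scalar field, with nothing discarded. We use coherent states, the vanishing-source case of a construction of Benini, Dappiaggi and Schenkel \cite{BDS}. These authors regard a field equation with a source as an affine equation, and they induce states from a reference state by shifting the field with a classical solution. The shift preserves positivity and the singularity structure. For a fixed metric, (\ref{eqn:SCE}) is an affine equation for the two-point function. We take the ground state as origin and shift it by a classical bound state. This splits $T_{ab}(\omega)$ exactly into a classical part and a functional of the metric alone. Our main estimate shows that this functional is analytic and that its nonlinear terms cost no more regularity than its linearization recovers, logarithms included. The equation can then be solved by a contraction argument, uniformly in the gravitational coupling.

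Several tools come from elsewhere. Point splitting in imaginary time is the method of \cite{CH,AHS}. Fixed point arguments based on the loop expansion were developed for the Dirac vacuum in \cite{HLS}. The logarithm in the linearized equation is well known \cite{Duff,Horowitz}. Bifurcation from the Newtonian limit was used for the classical Einstein--Dirac system in \cite{RotaNodari,Stuart}, and it rests on the results of \cite{Lieb,Lenzmann}.

The paper is organized as follows. Section \ref{sec:prelim} fixes our notation and the renormalization prescription. In Section \ref{sec:states} we induce the states and reduce (\ref{eqn:SCE}) to two scalar equations. Section \ref{sec:vacuum} contains the analysis of the vacuum polarization, and in Section \ref{sec:lin} we invert the linearized equations. The main result, Theorem \ref{theo:main}, is proven in Section \ref{sec:existence}. Section \ref{sec:example} treats the example of a single particle. Appendix \ref{app:choquard} collects what we need about the Choquard equation.

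\section{\label{sec:prelim}Preliminaries and notation}

We use the signature $(-,+,+,+)$ and units in which $\hbar$ and the mass $m$ of the field equal one. The only parameter left is $\ell^2:=8\pi G$, so $\ell$ is the particle mass in reduced Planck units. We write $\jb{k}:=(1+k^2)^{1/2}$ and $L(k):=\log(1+k^2)$.

\subsection{The stress-energy tensor}

The real scalar field obeys $P\phi=0$, where $P:=\Box-1-R/6$. Square brackets denote coincidence limits. For a smooth function $W$ of two points we set $\rho:=[W]$, $A_{ab}:=[\nabla_{(a}\nabla'_{b)}W]$ and
\begin{equation}\label{eqn:Tclass}
T_{ab}[W]:=A_{ab}-\tfrac12 g_{ab}(\tr A+\rho)+\tfrac16\big(G_{ab}-\nabla_a\nabla_b+g_{ab}\Box\big)\rho~.
\end{equation}
If $W$ solves the field equation in both arguments, then $T_{ab}[W]$ is conserved and
\begin{equation}\label{eqn:traces}
\tr A=\tfrac12\Box\rho-(1+R/6)\rho~,\qquad \tr T[W]=-\rho~.
\end{equation}

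A state $\omega$ is {\bf Hadamard} if its two-point function differs, near the diagonal, from the Hadamard parametrix by a smooth function $W_\omega$. We use the following standard facts \cite{Wald,Moretti,HW}. The tensor $T_{ab}(\omega)$ is conserved. It equals $T_{ab}[W_\omega]$ up to a state independent polynomial in the curvature with at most four derivatives of the metric. The first identity in (\ref{eqn:traces}) holds for $W_\omega$ up to a term of the same kind. The trace is
\begin{equation}\label{eqn:anomaly}
\tr T(\omega)=-[W_\omega]+\beta\,\Box R+c_0+c_1R+(\text{terms quadratic in the curvature})~.
\end{equation}
There are four renormalization constants. They multiply $g_{ab}$, $G_{ab}$ and the variational derivatives of the integrals of $R^2$ and of the squared Weyl tensor. The third allows $\beta$ to take any real value.

\begin{assu}\label{assu:ren}
The renormalization constants are fixed, independently of $\ell$, in such a way that $T_{ab}$ vanishes in the Minkowski vacuum and $\beta<0$.
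\end{assu}

The first condition says that the cosmological constant is zero. The second says that the operator $1+\ell^2\beta\Box$, which acts on $R$ in the trace of (\ref{eqn:SCE}), has a positive squared mass. The other two constants are arbitrary.

\subsection{Static spacetimes and ground states}

On $\bbR\times\bbR^3$ we consider the metrics
\begin{equation}\label{eqn:metric}
g=-e^{2a(x)}dt^2+e^{2b(x)}dx^2~,\qquad u:=a-b~,\quad v:=a+2b~,\quad h:=(u,v)~.
\end{equation}
From now on $\nabla$ and $\Delta$ refer to the Euclidean metric. With $n:=e^{-a}\partial_t$ one has
\begin{align}
G_{nn}&=-e^{-2b}\big(2\Delta b+|\nabla b|^2\big)~,\label{eqn:Gnn}\\
R&=-2e^{-2b}\big(\Delta v+|\nabla a|^2+\nabla a\cdot\nabla b+|\nabla b|^2\big)~.\label{eqn:R}
\end{align}
The substitution $\phi=e^{-(a+b)/2}\chi$ turns the field equation into
\begin{equation}\label{eqn:chi}
(1+\alpha)\,\partial_t^2\chi+(1-\Delta+Y)\chi=0~,
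\end{equation}
where
\begin{equation}\label{eqn:alphaY}
\alpha:=e^{-2u}-1~,\qquad Y:=e^{2b}-1+\tfrac16\Delta u-\tfrac1{12}|\nabla u|^2~.
\end{equation}
Notice that $\alpha$ depends only on $u$ and that $Y$ contains no derivative of $v$. This is the benefit of conformal coupling.

We write Fourier representations as $f(x)=\int e^{ik\cdot x}\hat f(k)\,dk$.

\begin{defi}
We call $h$ {\bf small} if it is real, $\hat u$ and $\hat v$ are measures with finite moments of all orders, and $\int\jb{k}^2(|\hat u|+|\hat v|)\le\delta_0$. Here $\delta_0>0$ is a sufficiently small fixed number.
\end{defi}

For small $h$ the functions $a$ and $b$ are smooth and bounded, so $g$ is globally hyperbolic. The measures $\hat\alpha$ and $\hat Y$ have finite moments and total variation $O(\delta_0)$. The operator $\mathsf H:=(1+\alpha)^{-1}(1-\Delta+Y)$ on $L^2((1+\alpha)dx)$ is self-adjoint, with a positive lower bound. It defines the ground state $\omega_0$, in which the two-point function of $\chi$ is the integral kernel of $e^{-it\sqrt{\mathsf H}}/(2\sqrt{\mathsf H})$. This state is Hadamard \cite{SV,Radzikowski}.

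If $W$ is a bisolution invariant under time translations, then (\ref{eqn:Tclass}) and (\ref{eqn:traces}) give
\begin{equation}\label{eqn:Tnn}
T_{nn}[W]=e^{-2a}\eta+\DD\rho~,\qquad \DD:=\tfrac1{12}e^{-2b}\big(\Delta+\nabla(3a+b)\cdot\nabla\big)+\tfrac16R_{nn}~,
\end{equation}
where $\eta:=[\partial_t\partial_{t'}W]$. With $W=W_{\omega_0}$ the same formula gives $T_{nn}(\omega_0)$, up to a curvature polynomial as above.

\subsection{Multilinear operators}

A continuous function $\Gamma$ of $k=(k_1,\dots,k_n)\in(\bbR^3)^n$ defines the operator
\begin{equation}
\Gamma(f_1,\dots,f_n)(x):=\int e^{i(k_1+\dots+k_n)\cdot x}\,\Gamma(k)\,\hat f_1(k_1)\cdots\hat f_n(k_n)\,dk~.
\end{equation}
We call $\Gamma$ its {\bf kernel}. All our kernels are real and $O(3)$-invariant.

\begin{defi}\label{defi:O}
For kernels, $\Gamma=O(B)$ means the following. The function $\lambda\mapsto\Gamma(\lambda k)$ extends holomorphically to $|\lambda-1|<1/4$, and its modulus there is at most $C^nB(k)$. The constant $C$ is independent of $n$, of $k$ and of all parameters.
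\end{defi}

By Cauchy's inequalities each Euler derivative $(k\cdot\partial_k)^j\Gamma$ is then bounded by $C_j^nB(k)$. Polynomial and exponential factors in $n$ will be absorbed into the constants without comment.

A {\bf series} in $h$ is a sum, over $n\ge1$ and over all choices $h_i\in\{u,v\}$, of terms $\Gamma(h_1,\dots,h_n)$. We speak of $u$-slots and $v$-slots accordingly.

\section{\label{sec:states}Induction of states}

Let $s$ be a smooth real solution of $Ps=0$. The shift $\phi\mapsto\phi+s\,\mathbf 1$ is an automorphism of the field algebra. Pulling back $\omega_0$ gives a state with two-point function $\omega_{0,2}+s\otimes s$. This is the induced state of \cite[Section 8]{BDS} for a vanishing source, that is, a coherent state. It is not stationary in general, but an average over a periodic orbit of solutions is.

Let $h$ be small, let $\Omega>0$, and let $\psi\ne0$ be a real function in $H^2(\bbR^3)$ with
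\begin{equation}\label{eqn:bound}
\big(1-\Omega^2-\Delta+Y-\Omega^2\alpha\big)\psi=0~.
\end{equation}
We define
\begin{equation}\label{eqn:N}
\Phi:=e^{-(a+b)/2}\psi~,\qquad N:=\Omega\int(1+\alpha)\psi^2\,dx~.
\end{equation}

\begin{lem}\label{lem:states}
There is a stationary Hadamard state $\omega_N$ with two-point function
\begin{equation}\label{eqn:twopoint}
\omega_{0,2}+\Phi(x)\Phi(x')\cos\Omega(t-t')~.
\end{equation}
If $N$ is an integer, $\omega_N$ can be chosen to be a pure $N$-particle state.
\end{lem}
\begin{proof}
By (\ref{eqn:chi}) the functions $s_\vartheta:=\sqrt2\,\Phi\cos(\Omega t+\vartheta)$ are smooth solutions. The average over $\vartheta\in[0,2\pi]$ of the induced states is stationary and has the two-point function (\ref{eqn:twopoint}). The added term is smooth, so the state is Hadamard.

The mode $f:=(2N)^{-1/2}\Phi e^{-i\Omega t}$ has unit Klein--Gordon norm and is an eigenvector of the one-particle Hamiltonian. For integer $N$, the Fock vector with $N$ particles in this mode defines a pure stationary state. Its two-point function is $\omega_{0,2}+N(f\otimes\bar f+\bar f\otimes f)$, which is again (\ref{eqn:twopoint}).
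\end{proof}

We collect the terms of (\ref{eqn:SCE}) that depend only on the metric in
\begin{equation}\label{eqn:EE}
\EE(h):=\big(G_{nn}-\ell^2T_{nn}(\omega_0)\,,\;-R-\ell^2\tr T(\omega_0)\big)~.
\end{equation}

\begin{propo}\label{propo:reduction}
Let $h$ and $\psi$ as above be radial and suppose that
\begin{equation}\label{eqn:reduced}
\EE(h)=\ell^2\big(e^{-2a}\Omega^2\Phi^2+\DD(\Phi^2)\,,\;-\Phi^2\big)~.
\end{equation}
Then $(g,\omega_N)$ solves (\ref{eqn:SCE}).
\end{propo}
\begin{proof}
The tensor $E_{ab}:=G_{ab}-\ell^2T_{ab}(\omega_N)$ is smooth and conserved. It is invariant under time translations, time reflection and rotations. Hence it is determined by $E_{nn}$ and by its radial and tangential eigenvalues $E_r$ and $E_\perp$. By (\ref{eqn:traces}), (\ref{eqn:Tnn}) and (\ref{eqn:twopoint}), equation (\ref{eqn:reduced}) says that $E_{nn}=0$ and $E_r+2E_\perp=0$. With $r=|x|$, the conservation law becomes
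\[
0=E_r'+a'E_r+2(E_r-E_\perp)\big(\log(re^b)\big)'=E_r'+E_r\,\big(a+3\log(re^b)\big)'~.
\]
Thus $r^3e^{a+3b}E_r$ is constant. It vanishes at $r=0$, so $E_{ab}=0$.
\end{proof}

\section{\label{sec:vacuum}Vacuum polarization}

We now expand $T_{nn}(\omega_0)$ and $\tr T(\omega_0)$ in series. Throughout this section $h$ is small but need not be radial, and $\rho$, $\eta$ refer to $W_{\omega_0}$.

For $n\ge1$ and $\mu\ge1$ we define
\begin{equation}
I_n(k;\mu):=\int\frac{d^3p}{(2\pi)^3}\prod_{j=0}^n\frac1{(p+k_1+\dots+k_j)^2+\mu^2}~.
\end{equation}
For $d\in\{0,2,4\}$ let $I_{n,d}$ be $I_n$ minus its Taylor polynomial of degree $d$ at $k=0$. We put $\kappa:=\sum_i|k_i|$.

\begin{lem}\label{lem:loop}
The Taylor term of degree $i\le4$ of $I_n$ vanishes for odd $i$. For even $i$ it is $\mu^{1-2n-i}$ times a polynomial which is independent of $\mu$ and is $O(\kappa^i)$. Moreover,
\begin{equation}\label{eqn:loop}
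I_{n,d}=O\Big(\mu^{1-2n}(\kappa/\mu)^d\min\{1,\kappa^2/\mu^2\}\Big)~.
\end{equation}
\end{lem}
\begin{proof}
The function $I_n$ is even in $k$ and satisfies $I_n(\lambda k;\mu)=\lambda^{1-2n}I_n(k;\mu/\lambda)$ for $\lambda>0$. For $|\lambda-1|<1/4$ we have $|p^2+\mu^2/\lambda^2|\ge c\,(p^2+\mu^2)$. H\"older's inequality therefore gives $I_n=O(\mu^{1-2n})$.

For $z\in\mathbb C^3$ with $|z|\le\mu/4$ we have $|(p+z)^2+\mu^2|\ge(p^2+\mu^2)/2$. Hence $I_n(\lambda k;\mu)$ is also holomorphic in the disc $|\lambda|\le\mu/(4\kappa)$, where it is bounded by $C^n\mu^{1-2n}$. Cauchy's inequalities on this disc give the claim about the Taylor terms, and they give (\ref{eqn:loop}) for $\kappa\le\mu/8$. For $\kappa>\mu/8$ we estimate $I_n$ and its Taylor terms separately.
\end{proof}

\begin{defi}
A {\bf local expression of order $d$} is an $O(3)$-covariant finite sum of terms of two kinds. The first kind is a monomial in the derivatives of $a$ and $b$, with at most $d$ derivatives in total, times an analytic function of $(a,b)$. The second kind is an analytic function of $(a,b,Y)$. Analytic means analytic near the origin.
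\end{defi}

In what follows $\nu\in\bbR$ is a Euclidean frequency and $\mu=\jb{\nu}$. For $s\in\{0,1\}$ we define
\begin{equation}\label{eqn:rs}
r_s:=\sum_{n\ge1}(-1)^n\sum_{J\subseteq\{1,\dots,n\}}\int\frac{d\nu}{2\pi}\,\nu^{2s+2(n-|J|)}\,I_{n,d}(\,\cdot\,;\mu)(f_1,\dots,f_n)~.
\end{equation}
Here $f_i:=Y$ for $i\in J$ and $f_i:=\alpha$ otherwise, and $d:=\max\{2s+2-2|J|,0\}$.

By (\ref{eqn:loop}), after integration over $\nu$ the kernel of a term with $|J|=j$ is
\begin{equation}\label{eqn:rsbound}
O\big(\kappa^dL(\kappa)\big)\quad\text{if }j\le s+1~,\qquad O\big(\min\{1,\kappa^2\}\big)\quad\text{if }j>s+1~.
\end{equation}
Indeed, in the first case the integrand is $O(\kappa^d\mu^{-1}\min\{1,\kappa^2/\mu^2\})$. In the second it is $O(\mu^{-3}\min\{1,\kappa^2\})$. Any power of $\kappa$ can be charged to the largest momentum, at a cost polynomial in $n$. Hence (\ref{eqn:rs}) converges absolutely for small $h$, and so do its derivatives in $x$.

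\begin{lem}\label{lem:rep}
The difference $\rho-e^{-(a+b)}r_0$ is a local expression of order $2$. The sum $\eta+e^{-(a+b)}r_1$ is a local expression of order $4$.
\end{lem}
\begin{proof}
Fix $x$, and let $\WW(t)$ be the two-point function of $\chi$ at the points $(t,x)$ and $(0,x)$. It is the boundary value of a function holomorphic in $\operatorname{Im}t<0$. We compute the expansion of $\WW(-i\tau)$ for $\tau\downarrow0$ in two ways.

Step 1: On the same pair of points the Hadamard parametrix equals
\[
\frac{z_0+z_1t^2+z_2t^4}{(t-i0)^2}+(z_3+z_4t^2)\log\big(i(t-i0)\big)~,
\]
up to a $C^3$ function with vanishing $2$-jet at $t=0$. The $z_i$ arise from the Taylor coefficients of the world function and of the Hadamard coefficients. Thus $z_1,z_3$ are local expressions of order $2$, and $z_2,z_4$ are of order $4$.

If we subtract these terms from $e^{-(a+b)}\WW$, we are left with a holomorphic function whose boundary values near $t=0$ are $C^3$, with $2$-jet $\rho-\frac12\eta t^2$. This function is therefore $C^2$ up to the boundary near $t=0$. Consequently, $e^{-(a+b)}\WW(-i\tau)$ is a linear combination of $\tau^{-2}$, $\log\tau$, $1$, $\tau^2\log\tau$ and $\tau^2$, up to $o(\tau^2)$. The coefficient of $1$ is $\rho$ plus a local expression of order $2$. The coefficient of $\tau^2$ is $\eta/2$ plus a local expression of order $4$.

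Step 2: For $\tau>0$ we have
\[
\frac{e^{-\tau\sqrt{\mathsf H}}}{2\sqrt{\mathsf H}}=\int\frac{d\nu}{2\pi}\,e^{i\nu\tau}(\mathsf H+\nu^2)^{-1}~.
\]
The integral kernel of $(\mathsf H+\nu^2)^{-1}$ with respect to $(1+\alpha)dx$ is that of $(\mu^2-\Delta+U_\nu)^{-1}$ with respect to $dx$, where $U_\nu:=Y+\nu^2\alpha$. The total variation of $\hat U_\nu$ is $O(\delta_0\mu^2)$, so the Born series in $U_\nu$ converges.

Its zeroth term gives the Minkowski two-point function, whose expansion has constant coefficients. The remaining terms sum to a continuous integral kernel which is bounded by $C\mu$. On the diagonal it equals
\[
\gamma(\nu):=\sum_{n\ge1}(-1)^nI_n(\,\cdot\,;\mu)(U_\nu,\dots,U_\nu)~.
\]
Its contribution to $\WW(-i\tau)$ is the Fourier transform $\int e^{i\nu\tau}\gamma(\nu)\,d\nu/2\pi$, taken in the sense of distributions and restricted to $\tau>0$.

Step 3: Fix $s$, expand $U_\nu$, and split each $I_n$ into $I_{n,d}$ and its Taylor polynomial, with $d$ as in (\ref{eqn:rs}). The part of $\gamma$ containing the $I_{n,d}$ is even in $\nu$ and integrable against $\mu^{2s}$. Its Fourier transform is $C^{2s}$, and the coefficient of $\tau^{2s}$ is $r_0$ for $s=0$ and $-r_1/2$ for $s=1$.

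The Taylor terms with $j>s+1$ factors $Y$ contain no derivatives of $\alpha$ or $Y$. They are also integrable against $\mu^{2s}$, and they contribute an analytic function of $(\alpha,Y)$.

Consider finally the Taylor terms with $j\le s+1$. By Lemma \ref{lem:loop}, their sum over $n$ is a finite sum of products of two factors. The first is a monomial in $Y$ and in the derivatives of $\alpha$ and $Y$. It contains $j$ factors $Y$ and at most $2s+2-2j$ further derivatives, so it is a local expression of order $2s+2$. The second has the form $\nu^{2i}\mu^{1-2i'}F(\nu^2\alpha/\mu^2)$, with integers $0\le i\le i'$ and $F$ holomorphic near $0$. This factor is smooth in $\nu$ and holomorphic in $\alpha$. For large $|\nu|$ it has a convergent expansion in $|\nu|,|\nu|^{-1},|\nu|^{-3},\dots$. Its Fourier transform therefore has an expansion of the type found in Step 1, with coefficients analytic in $\alpha$.

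Comparing the coefficients of $\tau^{2s}$ with those of Step 1 proves the lemma.
\end{proof}

To state the main estimate, we attach to the two kinds of slots the weights
\begin{equation}
p_v(k):=k^2\jb{k}^2~,\qquad p_u(k):=k^2\jb{k}^2+k^4L(k)~.
\end{equation}
We write $p_i$ for the weight of the $i$-th slot.

\begin{propo}\label{propo:vacuum}
For small $h$, the functions $T_{nn}(\omega_0)$ and $\tr T(\omega_0)$ are series in $h$ with kernels
\begin{equation}\label{eqn:tame}
O\Big(\sum_ip_i(k_i)\prod_{j\ne i}\jb{k_j}^2\Big)~.
\end{equation}
The Fourier transforms of their linear terms are, respectively,
\begin{align}
&\frac{k^4L(k)}{1440\pi^2}\,\hat u+O\big(k^2\jb{k}^2\big)\,\hat u+O\big(k^2\jb{k}^2\big)\,\hat v~,\label{eqn:linTnn}\\
&-2\beta k^4\,\hat v+O\big(k^2(1+L(k))\big)\,\hat u+O\big(k^2(1+L(k))\big)\,\hat v~.\label{eqn:lintr}
\end{align}
The linear kernels are analytic functions of $k^2$ near $k=0$.
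\end{propo}
\begin{proof}
We insert Lemma \ref{lem:rep} into (\ref{eqn:Tnn}) and (\ref{eqn:anomaly}), and we expand $\alpha$, $Y$ and all analytic coefficients in powers of $h$. Let $K$ be the largest $|k_i|$. Let $K_u$ be the largest $|k_i|$ among the $u$-slots, or zero if there is none.

We first consider the terms which come from $r_1$, $\DD(e^{-(a+b)}r_0)$ and $r_0$. By (\ref{eqn:alphaY}), $\alpha$ has only $u$-slots and kernels $O(1)$, while $Y$ has kernels $O(\jb{K_u}^2)$. A product of factors $Y$ has kernels $O(\prod_i\jb{k_i}^2)$. Applying $\DD$ multiplies a bound by $K^2$. Hence (\ref{eqn:rsbound}) shows that these terms have kernels
\begin{equation}\label{eqn:twotypes}
O\big(K^2L(K)\jb{K_u}^2\big)\qquad\text{or}\qquad O\Big(K^2\prod_i\jb{k_i}^2\Big)~.
\end{equation}
The first bound covers the terms of $r_1$ and $\DD(e^{-(a+b)}r_0)$ with at most one factor $Y$. The second covers all others, because $L(K)\le K^2$.

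Next we consider the local terms. Their part without derivatives is what they give for constant $a$ and $b$. In that case $r_0=r_1=0$ and $\omega_0$ is the Minkowski vacuum, so this part vanishes by Assumption \ref{assu:ren}. Terms with exactly one derivative are excluded by reflection invariance. In an analytic function of $(a,b,Y)$, every term with derivatives contains the factor $Y-(e^{2b}-1)$, whose kernels are $O(K^2)$. Thus the local terms obey the second bound in (\ref{eqn:twotypes}).

Let $i$ be a slot with $|k_i|=K$. The second bound in (\ref{eqn:twotypes}) equals $p_v(k_i)\prod_{j\ne i}\jb{k_j}^2$. If $i$ is a $u$-slot, the first bound is at most $p_u(k_i)$. If $i$ is a $v$-slot, it is at most $p_v(k_i)\jb{K_u}^2$. This proves (\ref{eqn:tame}).

We turn to the linear terms. One has
\[
I_1=\frac{\arctan(|k|/2\mu)}{4\pi|k|}=\sum_{d\text{ even}}b_d\,\frac{k^d}{\mu^{1+d}}~,\qquad b_0=\frac1{8\pi}~,\quad b_2=-\frac1{96\pi}~,\quad b_4=\frac1{640\pi}~,
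\]
where the expansion holds for $|k|<2\mu$. Put $J_d:=\int\nu^dI_{1,d}\,d\nu/2\pi$, which is analytic in $k^2$ near $0$. We claim that
\begin{equation}\label{eqn:Jd}
J_d=-\frac{b_d}{2\pi}\,k^dL(k)+O\big(k^d\min\{1,k^2\}\big)~.
\end{equation}
For $|k|\le1$ this follows from (\ref{eqn:rsbound}). For $|k|>1$, the region $|\nu|>|k|$ contributes $O(k^d)$ by (\ref{eqn:loop}). In the region $|\nu|<|k|$ we write $I_{1,d}=I_{1,d-2}-b_dk^d\mu^{-1-d}$, with $I_{1,-2}:=I_1$. The first summand contributes $O(k^d)$, by (\ref{eqn:loop}) if $d>0$ and by $I_1=O(1/|k|)$ if $d=0$. The second gives the logarithm.

To linear order, $\hat\alpha=-2\hat u$ and $\hat Y=2\hat b-k^2\hat u/6$, while $-\hat r_1=J_4\hat\alpha+J_2\hat Y$ and $\hat r_0=-J_2\hat\alpha-J_0\hat Y$. The terms of size $k^4L(k)$ in $-\hat r_1$ and of size $k^2L(k)$ in $\hat r_0$ are therefore
\[
\Big(\frac1{640}-\frac1{1152}\Big)\frac{k^4L(k)}{\pi^2}\,\hat u=\frac{k^4L(k)}{1440\pi^2}\,\hat u~,\qquad
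\Big(\frac1{96}-\frac1{96}\Big)\frac{k^2L(k)}{\pi^2}\,\hat u=0~.
\]
All other linear terms of $T_{nn}(\omega_0)$ are $O(k^2\jb{k}^2)$, which gives (\ref{eqn:linTnn}). Formula (\ref{eqn:lintr}) follows from (\ref{eqn:anomaly}), from (\ref{eqn:Jd}) and from $\hat R=2k^2\hat v$ at linear order.
\end{proof}

\section{\label{sec:lin}Linearization}

By (\ref{eqn:Gnn}), (\ref{eqn:R}) and Proposition \ref{propo:vacuum} we can write
\begin{equation}
\EE(h)=\bfL h+\bfN(h)~,
\end{equation}
where $\bfL(k)$ is a $2\times2$ matrix of Fourier multipliers and $\bfN$ is a series with $n\ge2$. We introduce the weights
\begin{equation}
q_u(k):=k^2\big(1+\ell^2k^2L(k)\big)~,\qquad q_v(k):=k^2\big(1+\ell^2k^2\big)~.
\end{equation}
For $\ell\le1$ we have $k^2+\ell^2p_i\le Cq_i$. The kernels of $G_{nn}$ and $R$ are $O(\sum_ik_i^2)$. Hence, uniformly in $\ell$, the kernels of $\bfN$ are
\begin{equation}\label{eqn:Nbound}
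O\Big(\sum_iq_i(k_i)\prod_{j\ne i}\jb{k_j}^2\Big)~.
\end{equation}
The next proposition shows that inverting $\bfL$ recovers exactly these weights.

\begin{propo}\label{propo:inverse}
For all sufficiently small $\ell>0$ the matrix $\bfL(k)$ is invertible for $k\ne0$. The matrices
\[
\operatorname{diag}(q_u,q_v)\,\bfL^{-1}\qquad\text{and}\qquad\bfM:=k^2\,\bfL^{-1}
\]
extend continuously to $k=0$. They and their Euler derivatives are bounded uniformly in $k$ and $\ell$. Moreover, $\bfM-\bfM_0$ and its Euler derivatives are bounded by constants times $\ell\jb{k}^2$, where
\begin{equation}
\bfM_0^{-1}:=\begin{pmatrix}-2/3&2/3\\0&-2\end{pmatrix}~.
\end{equation}
\end{propo}
\begin{proof}
The linear part of $(G_{nn},-R)$ is $k^2\bfM_0^{-1}\hat h$. Let $\bfB:=\bfL\operatorname{diag}(q_u,q_v)^{-1}$. By (\ref{eqn:linTnn}) and (\ref{eqn:lintr}) its entries are continuous at $k=0$ and satisfy
\begin{align*}
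\bfB_{11}&=-\frac{\frac23+\ell^2k^2L(k)/(1440\pi^2)+O(\ell^2\jb{k}^2)}{1+\ell^2k^2L(k)}~,&
\bfB_{12}&=\frac{\frac23+O(\ell^2\jb{k}^2)}{1+\ell^2k^2}~,\\
\bfB_{21}&=\frac{O\big(\ell^2(1+L(k))\big)}{1+\ell^2k^2L(k)}~,&
\bfB_{22}&=-\frac{2+2|\beta|\ell^2k^2+O\big(\ell^2(1+L(k))\big)}{1+\ell^2k^2}~.
\end{align*}
All entries are bounded, together with their Euler derivatives. The error terms in $\bfB_{11}$, $\bfB_{21}$ and $\bfB_{22}$ are bounded by $C/|\log\ell|$, as one sees by treating $|k|\le\ell^{-1/2}$ and $|k|>\ell^{-1/2}$ separately. The remaining parts of $\bfB_{11}$ and $\bfB_{22}$ are bounded away from zero. This is where the sign of the logarithm and the condition $\beta<0$ enter. Thus $|\det\bfB|\ge c>0$ for small $\ell$, and the assertions on $\bfB^{-1}$ and $\bfM$ follow.

Finally, $\bfM-\bfM_0=\bfM(\bfM_0^{-1}-\bfL/k^2)\bfM_0$. This expression and its Euler derivatives are bounded by constants times $\min\{1,\ell^2\jb{k}^3\}\le\ell\jb{k}^2$.
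\end{proof}

\section{\label{sec:existence}Existence of static solutions}

Let $Q_0$ be the ground state of the Choquard equation (see Appendix \ref{app:choquard}),
\begin{equation}\label{eqn:choquard}
(1-\Delta)Q_0=\UU_0\,Q_0~,\qquad\UU_0:=(-\Delta)^{-1}Q_0^2~.
\end{equation}
We use a rescaled variable $y\in\bbR^3$ with Fourier variable $\xi$.

Choose a decreasing sequence $\gamma_j>0$ and put $w(\xi):=\sum_{n\ge0}\gamma_1\cdots\gamma_n|\xi|^n/n!$. The binomial theorem gives $w(\xi+\xi')\le w(\xi)w(\xi')$, and $w$ grows faster than any polynomial. We define
\begin{equation}
\|f\|_1:=\sum_{j=0}^4\big\|w\,(\xi\cdot\partial_\xi)^j\hat f\big\|_{L^1}~,\qquad
\|f\|:=\|f\|_1+\sum_{j=0}^4\big\|w\,(\xi\cdot\partial_\xi)^j\hat f\big\|_{L^\infty}~.
\end{equation}
Let $\sfX$ be the Banach space of real radial functions with continuous $\hat f$ and $\|f\|<\infty$. Let $\sfZ:=(1-\Delta)^{-1}\sfX$, with the induced norm. Since $Q_0$ is a Schwartz function, we can let the $\gamma_j$ decrease so fast that $Q_0\in\sfZ$. As $\xi^{-2}$ is integrable near the origin,
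\begin{equation}\label{eqn:newton}
\|(1-\Delta)(-\Delta)^{-1}f\|_1\le C\|f\|~.
\end{equation}

\begin{lem}\label{lem:multi}
Let $\Gamma$ be a kernel which is continuous away from the origin, and also at the origin if $n=1$. Suppose that its Euler derivatives of order at most four are bounded by $B$. Then, for each $i$,
\[
\|\Gamma(f_1,\dots,f_n)\|\le C^nB\,\|f_i\|\prod_{j\ne i}\|f_j\|_1~,
\]
and $\Gamma(f_1,\dots,f_n)\in\sfX$ if $f_i\in\sfX$ and the other $f_j$ are real and radial. The estimate also holds with $\|\cdot\|_1$ in place of $\|\cdot\|$.
\end{lem}
\begin{proof}
For the terms without Euler derivatives, use Young's inequality and the submultiplicativity of $w$. The operator $\mathsf e:=y\cdot\partial_y$ acts on Fourier transforms as $-3-\xi\cdot\partial_\xi$. It satisfies
\[
\mathsf e\,\Gamma(f_1,\dots,f_n)=\sum_j\Gamma(f_1,\dots,\mathsf ef_j,\dots,f_n)-(\xi\cdot\partial_\xi\Gamma)(f_1,\dots,f_n)~.
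\]
Iterating this identity handles the remaining terms. Continuity of the Fourier transform follows from dominated convergence.
\end{proof}

We can now prove our main result.

\begin{theo}\label{theo:main}
Under Assumption \ref{assu:ren} there are $\ell_0,c>0$ with the following property. For all $0<\ell\le\ell_0$ and $0<N\le c\,\ell^{-2}$ there exist a smooth, spherically symmetric metric $g$ of the form (\ref{eqn:metric}) and a bound state $(\psi,\Omega)$ with particle number $N$, such that $g$ and the Hadamard state $\omega_N$ of Lemma \ref{lem:states} solve the semiclassical Einstein equation on all of $\bbR^4$. Put $\delta:=\ell+\ell^4N^2$. Then:
\begin{itemize}
\item[(i)] The spacetime is globally hyperbolic and geodesically complete.
\item[(ii)] It is asymptotically flat, $|\partial^\gamma a|+|\partial^\gamma b|=O(|x|^{-1-|\gamma|})$ for $|\gamma|\le2$. Its ADM mass exists and equals $N(1+O(\delta))>0$.
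\item[(iii)] One has $\Omega^2=1-\eps^2$ with $\eps=\ell^2N\,\|Q_0\|_{L^2}^{-2}\,(1+O(\delta))$. Uniformly in $y$, the functions
\[
\ell\eps^{-2}\psi(y/\eps)-Q_0(y)~,\qquad\eps^{-2}a(y/\eps)+\tfrac12\UU_0(y)~,\qquad\eps^{-2}b(y/\eps)-\tfrac12\UU_0(y)
\]
are $O(\delta)$.
\end{itemize}
\end{theo}
\begin{proof}
Step 1 (ansatz): We fix small $\eps,\ell>0$. As unknowns we take the source $\sigma=(\sigma_1,\sigma_2)\in\sfX^2$ of the linearized equations and a function $Q\in\sfZ$. We set $\Omega^2:=1-\eps^2$ and
\begin{equation}\label{eqn:ansatz}
h(x):=\eps^2H(\eps x)~,\qquad\hat H(\xi):=\xi^{-2}\,\bfM(\eps\xi)\,\hat\sigma(\xi)~,\qquad\psi(x):=\ell^{-1}\eps^2Q(\eps x)~.
\end{equation}
Then $(\bfL h)(x)=\eps^4\sigma(\eps x)$. When taking norms we regard all functions as functions of $y=\eps x$. A kernel $\Gamma(k)$ then becomes $\Gamma(\eps\xi)$, which does not affect bounds on Euler derivatives. Proposition \ref{propo:inverse}, (\ref{eqn:newton}) and Lemma \ref{lem:multi} give, for $h_i\in\{u,v\}$,
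\begin{equation}\label{eqn:hbounds}
\|q_i(-i\nabla_x)h_i\|\le C\eps^4\|\sigma\|~,\qquad\|(1-\Delta_y)h_i\|_1\le C\eps^2\|\sigma\|~.
\end{equation}

Step 2 (the rescaled system): Let $(\sigma,Q)$ range over a fixed bounded set in the complexification of $\sfX^2\times\sfZ$. The constants below depend on this set, but not on $\eps$ or $\ell$.

Divide a kernel of $\bfN$ by the sum in (\ref{eqn:Nbound}). The quotient satisfies the hypotheses of Lemma \ref{lem:multi} with $B=C^n$. For the $i$-th summand we put the weight $q_i$ on the $i$-th factor and $\jb{k_j}^2$ on the others. By (\ref{eqn:hbounds}),
\[
\eps^{-4}\|\bfN(h)\|\le\sum_{n\ge2}C^n\eps^{2(n-1)}\le C\eps^2~.
\]
The operator $\DD$ contains two $x$-derivatives in each term, and each of them yields a factor $\eps$. So $\eps^{-4}$ times the right-hand side of (\ref{eqn:reduced}) is $(Q^2,-Q^2)+O(\eps^2)$ in $\sfX^2$.

In the norm $\|\cdot\|_1$ we have, by (\ref{eqn:alphaY}) and Proposition \ref{propo:inverse},
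\[
\eps^{-2}(Y-\Omega^2\alpha)=2\eps^{-2}a+O(\eps^2)=-(-\Delta_y)^{-1}(2\sigma_1+\sigma_2)+O(\eps^2+\ell)~.
\]
In the second equality we used $a=(2u+v)/3$ and replaced $\bfM$ by $\bfM_0$. The error of this replacement is $O(\ell)$ by (\ref{eqn:newton}).

Hence (\ref{eqn:reduced}) and (\ref{eqn:bound}) take the form $F(\sigma,Q)=\mathcal R_{\eps,\ell}(\sigma,Q)$, where $F:\sfX^2\times\sfZ\to\sfX^3$ is given by
\begin{equation}
F(\sigma,Q):=\Big(\sigma_1-Q^2\,,\;\sigma_2+Q^2\,,\;(1-\Delta)Q-Q\,(-\Delta)^{-1}(2\sigma_1+\sigma_2)\Big)~.
\end{equation}
The remainder $\mathcal R_{\eps,\ell}$ is holomorphic, real on real arguments, and bounded by $C(\eps^2+\ell)$. By Cauchy's inequalities its derivative obeys a bound of the same form. It depends continuously on $\eps>0$, because $\eps\partial_\eps$ acts on the kernels as one more Euler derivative.

Step 3 (contraction): The quadratic map $F$ vanishes at $X_0:=(Q_0^2,-Q_0^2,Q_0)$. Eliminating $\sigma_1$ and $\sigma_2$ reduces $DF(X_0)$ to the operator $L_+:\sfZ\to\sfX$, which is invertible by Lemma \ref{lem:Lplus}. Therefore, for $\eps\le\eps_0$ and $\ell\le\ell_0$, the map
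\[
X\mapsto X-DF(X_0)^{-1}\big(F(X)-\mathcal R_{\eps,\ell}(X)\big)
\]
is a contraction of a fixed small ball around $X_0$. Its fixed point lies within $C(\eps^2+\ell)$ of $X_0$ and depends continuously on $\eps$.

The weight $w$ dominates every polynomial, so by (\ref{eqn:hbounds}) the resulting $h$ is small once $\eps_0$ is. By Proposition \ref{propo:vacuum} the series we have used represents the true vacuum polarization of $g$. Proposition \ref{propo:reduction} now shows that $(g,\omega_N)$ solves (\ref{eqn:SCE}).

By (\ref{eqn:N}) the particle number is
\[
N=\eps\,\ell^{-2}\big(\|Q_0\|_{L^2}^2+O(\eps^2+\ell)\big)~.
\]
It is continuous in $\eps$ and tends to zero with $\eps$. Hence it takes every value in $(0,c\,\ell^{-2}]$, with $c:=\eps_0\|Q_0\|^2_{L^2}/2$. Statement (iii) follows from (\ref{eqn:ansatz}), since $\bfM_0$ maps $(1,-1)$ to $(-1,\frac12)$.

Step 4 (geometry): Along a geodesic, $e^{2a}\dot t$ and $g(\dot\gamma,\dot\gamma)$ are constant. Since $a$ and $b$ are bounded, so are $\dot t$ and $\dot x$. This proves completeness, and hence (i).

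Each component of $\hat H$ has the form $\xi^{-2}f(\xi)$. Here $f$ is radial and continuous, and its Euler derivatives up to order four are bounded and decay rapidly. Decompose $\hat H$ into dyadic pieces with $|\xi|\sim\lambda$ and integrate by parts four times. The corresponding piece of $\partial^\gamma H$ is bounded by $C\lambda^{1+|\gamma|}(1+\lambda|y|)^{-4}$. Summing over $\lambda$ gives $|\partial^\gamma H|\le C|y|^{-1-|\gamma|}$ for $|\gamma|\le2$.

Apply the same bounds to $f(\cdot/|y|)$, which converges pointwise to $f(0)$. Dominated convergence shows that $-|y|^2\partial_{|y|}H$ tends to $2\pi^2f(0)$. The ADM mass $M$ of the slices therefore exists, and
\[
GM=-\lim_{r\to\infty}r^2\partial_rb=\frac{\eps}{8\pi}\big(\|Q_0\|_{L^2}^2+O(\eps^2+\ell)\big)~.
\]
As $G=\ell^2/8\pi$, this is (ii).
\end{proof}

\begin{rem}
The constant $c$ does not depend on $\ell$. The theorem thus covers macroscopic bodies, with masses up to a fixed multiple of $m_{\mathrm{Planck}}^2/m$. This is the scale of the maximal mass of classical boson stars \cite{Kaup,RB}.
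\end{rem}

\begin{rem}
The theorem concerns weak fields, and it makes no statement about stability. Conformal coupling and the condition $\beta<0$ are essential for Proposition \ref{propo:inverse}. For other couplings the trace equation acquires a term of size $\ell^2k^4L(k)$. We expect it to give $\det\bfL$ a real zero near the Planck scale, and we do not treat that case.
\end{rem}

\section{\label{sec:example}Example: A single self-gravitating particle}

For small $\ell$ the value $N=1$ is allowed in Theorem \ref{theo:main}. The state can then be taken to be a pure one-particle state, and the spacetime is curved by this particle and by the vacuum which it polarizes. The stationary Schr\"odinger--Newton equation for a normalized wave function $\Psi$ reads
\begin{equation}\label{eqn:SN}
-\tfrac12\Delta\Psi+V\Psi=E\,\Psi~,\qquad\Delta V=4\pi G\,\Psi^2~.
\end{equation}
With $\eps_*:=8\pi G\,\|Q_0\|_{L^2}^{-2}$, its ground state is
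\[
\Psi_*(x)=\ell^{-1}\eps_*^2\,Q_0(\eps_*x)~,\qquad V_*(x)=-\tfrac12\eps_*^2\,\UU_0(\eps_*x)~,\qquad E_*=-\tfrac12\eps_*^2~.
\]

\begin{cor}
Under Assumption \ref{assu:ren} and for all sufficiently small $\ell$, the semiclassical Einstein equation has a static, asymptotically flat and geodesically complete solution whose state is a one-particle Hadamard state. Its wave function, potential and frequency satisfy
\[
\frac{\|\psi-\Psi_*\|_{L^\infty}}{\|\Psi_*\|_{L^\infty}}+\frac{\|a-V_*\|_{L^\infty}}{\|V_*\|_{L^\infty}}+\frac{|\Omega-1-E_*|}{|E_*|}=O(\ell)~.
\]
\end{cor}
\begin{proof}
Apply Theorem \ref{theo:main} with $N=1$. Then $\delta=O(\ell)$ and $\eps=\eps_*(1+O(\ell))$. The functions $y\cdot\partial_yQ_0$ and $y\cdot\partial_y\UU_0$ are bounded, so replacing $\eps$ by $\eps_*$ in (iii) costs a relative error $O(\ell)$.
\end{proof}

Thus, if (\ref{eqn:SCE}) is accepted as the field equation, the self-interaction in (\ref{eqn:SN}) survives the covariant renormalization of the stress-energy tensor. This says nothing about whether (\ref{eqn:SCE}) is physically valid for a single particle, which is the issue raised in \cite{AH}.

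\appendix
\section{\label{app:choquard}The Choquard equation}

Equation (\ref{eqn:choquard}) has a positive radial ground state $Q_0\in H^1(\bbR^3)$ \cite{Lieb}. It is smooth and decays exponentially \cite{MVS}, so by the equation it is a Schwartz function. The linearization at $Q_0$ is
\begin{equation}
L_+f:=(1-\Delta)f-\UU_0f-2Q_0\,(-\Delta)^{-1}(Q_0f)~.
\end{equation}
By \cite{Lenzmann}, the kernel of $L_+$ in $L^2(\bbR^3)$ is spanned by the three derivatives $\partial_iQ_0$. In particular it contains no nonzero radial function.

\begin{lem}\label{lem:Lplus}
The operator $L_+:\sfZ\to\sfX$ is an isomorphism.
\end{lem}
\begin{proof}
Let $V$ be $Q_0$ or $\UU_0$. We claim that $V(1-\Delta)^{-1}$ is compact on $\sfX$. We have $\|V\|_1<\infty$, and $\hat V$ is smooth away from the origin. Dilated cutoffs near $0$ and near infinity approximate $V$ in $\|\cdot\|_1$ by functions with Fourier transform in $C_0^\infty$. Likewise, the multiplier $\jb{\xi}^{-2}$ is a limit in operator norm of compactly supported multipliers. After both replacements, the image of the unit ball consists of functions whose Fourier transforms are supported in a fixed ball and bounded in $C^5$. Such a set is precompact in $\sfX$. The claim follows from Lemma \ref{lem:multi}.

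By (\ref{eqn:newton}), the operator $f\mapsto Q_0(-\Delta)^{-1}f$ is bounded on $\sfX$. Hence $L_+(1-\Delta)^{-1}$ is the identity plus a compact operator. It is injective, because the elements of $\sfZ$ are radial and lie in $H^2(\bbR^3)$. The Fredholm alternative completes the proof.
\end{proof}

\end{document}
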